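\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\pt}{\mathbf{p}}
\newcommand{\slie}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\congpf}{\xrightarrow{\ \sim\ }}

\begin{document}

\title{Symplectic isogenies of K3 surfaces and zero-cycles}
\author{Claude}
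\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a composition of Fourier--Mukai correspondences between arbitrarily twisted K3 surfaces acts as $\id$ on zero-cycles of degree zero whenever it fixes the two-form. Consequently, rational Hodge isometries act canonically on these Chow groups.
\end{abstract}
\maketitle

Chen and Li \cite{CL} have recently completed the proof that all symplectic automorphisms of a complex projective K3 surface $X$ act trivially on $\CH^2(X)$. For automorphisms of finite order this is the theorem of Voisin \cite{Voi} and Huybrechts \cite{HuyFin}. We extend it from automorphisms to isogenies.

Let $A(X)\subset\CH^2(X)$ be the $\QQ$-vector space of cycles of degree zero, and let $T(X)$ be the rational transcendental cohomology. An equivalence $\Phi\colon\Db(X,\alpha)\congpf\Db(X',\alpha')$ of twisted K3 surfaces induces, through $\ch_2$ of its kernel, an isomorphism $\Phi^A\colon A(X)\to A(X')$ and a Hodge isometry $\Phi^T\colon T(X)\to T(X')$.

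\begin{theorem}\label{thm:main}
Let $X=X_0,X_1,\dots,X_k=X$ be complex projective K3 surfaces and let
\[
\Phi_i\colon\Db(X_{i-1},\alpha_i)\congpf\Db(X_i,\beta_i),\qquad i=1,\dots,k,
\]
be equivalences, for arbitrary Brauer classes $\alpha_i,\beta_i$. If $\Phi_k^T\circ\dots\circ\Phi_1^T$ is the identity on $H^{2,0}(X)$, then $\Phi_k^A\circ\dots\circ\Phi_1^A=\id$ on $A(X)$.
\end{theorem}

No relation between $\beta_i$ and $\alpha_{i+1}$ is assumed, so the functors themselves cannot be composed. By \cite[Thm.\ 0.1]{HuyIso} and Witt's theorem, every Hodge isometry $T(X)\cong T(X')$ is induced by a chain of such equivalences. The theorem says that the choice of the chain does not matter.

\begin{corollary}\label{cor:functor}
There is a unique way to associate with each Hodge isometry $\varphi\colon T(X)\congpf T(X')$ an isomorphism $A(\varphi)\colon A(X)\congpf A(X')$, compatibly with composition, such that $A(\Phi^T)=\Phi^A$ for all twisted equivalences $\Phi$.
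\end{corollary}

There is also a consequence in higher dimension.

\begin{corollary}\label{cor:HK}
Let $M$ be a hyperk\"ahler variety birational to a smooth projective moduli space of stable objects on a twisted K3 surface, e.g.\ any variety of ${\rm K3}^{[n]}$-type, $n\geq2$, of Picard number at least four. Then symplectic birational automorphisms of $M$ act as $\id$ on $\CH_0(M)$.
\end{corollary}

For $k=1$ and trivial Brauer classes, Theorem \ref{thm:main} is Bloch's conjecture for autoequivalences. Building on \cite{HuySph,HuyMSRI}, Li, Yu and Zhang \cite{LYZ} proved it for Picard number at least three. They also treated some twisted autoequivalences, and Corollary \ref{cor:HK} for untwisted moduli spaces of Picard number at least four. Chen and Li \cite{CL} added anisotropic N\'eron--Severi lattices of rank two, and those remaining lattices for which a certain modular curve has genus zero. These proofs factor the action on cohomology into involutions and unipotent elements. As shown in \cite{CL}, such a factorization does not exist in general.

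We pass instead to twisted varieties of ${\rm K3}^{[n]}$-type with Lagrangian fibrations. Fourier transforms along the fibres produce an action of $\slie_2\times\slie_2$ on a common Chow group, and this yields enough relations between isogenies.

Several ideas are borrowed. Enlarging the lattice by going to higher dimension is mentioned as a possible strategy in \cite{CL}. Deforming a kernel until it becomes a graph goes back to \cite{HMS,HuySph,Rei}. We use Markman's hyperholomorphic bundles \cite{MarIso} to cross walls as Maulik, Shen, Yin and Zhang do in \cite{MSYZ}. Lemma \ref{lem:poincare} is a variant of the twisted Arinkin transforms of \cite{HaSh}, and Bai \cite{Bai} obtains Arinkin's sheaf from elliptic K3 surfaces by a similar deformation.

Bloch's conjecture for arbitrary correspondences is not proved here. In particular, we do not treat linear relations between the $A(\varphi)$ for surfaces with complex multiplication.

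\section{Lattices}

\subsection{}\label{sec:functor}
For a smooth projective variety $Y$ and $B\in H^2(Y,\QQ)$, let $\Db(Y,B)$ be the derived category of sheaves twisted by a locally constant cocycle of class $\exp(2\pi iB)$. The Chern character takes values in $\CH(Y)_\QQ$ and is normalized by $\ch(F)^r=\ch(F^{\otimes r})$ when $rB$ is integral. Adding $D\in\NS(Y)_\QQ$ to $B$ gives an equivalent category and multiplies $\ch$ by $e^{-D}$. An equivalence $\Phi$ with kernel $K$ acts on rational Chow groups and on cohomology by $\ch(K)\sqrt{\rm td}$. The latter action is denoted $\Phi^H$.

For a K3 surface $X$, Mukai vectors lie in $\Lambda(X,B):=e^{-B}\widetilde H(X,\ZZ)$. Put $\pt=(0,0,1)$. A \emph{Mukai lattice} is a lattice $\Lambda$ with a Hodge structure that is Hodge isometric to some $\Lambda(X,B)$. We write $N(\Lambda)$ for its space of rational $(1,1)$-classes.

By the surjectivity of the period map, an even unimodular lattice of signature $(4,20)$ with a Hodge structure of K3 type is a Mukai lattice as soon as $N(\Lambda)$ has signature $(2,*)$ and contains an isotropic line $e$. One can arrange that $e$ is spanned by $\pt$ and that a given orientation of the positive directions is the natural one. Then $L_e:=e^\perp/e\cong H^2(X,\ZZ)$. We use the same letter for a line and a primitive generator, and $U$ is the hyperbolic plane.

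We recall two results.

\begin{theorem}\label{thm:known}
{\rm i)} A Hodge isometry $\Lambda(X,B)\cong\Lambda(X',B')$ is induced by an equivalence if and only if it preserves the orientation \cite[Thm.\ 0.1]{HS}, \cite[Thm.\ B]{Rei}.

{\rm ii)} $\Phi^A$ depends only on $\Phi^H$ \cite{HuySph}, \cite[Thm.\ 3.6]{LYZ}.
\end{theorem}

The isometry $\epsilon\colon\Lambda(X,B)\to\Lambda(X,-B)$, $(r,l,s)\mapsto(-r,l,-s)$, reverses the orientation. Let it act as $\id$ on $A(X)$. Conjugation by $\epsilon$ amounts to dualizing a kernel, which does not change $\ch_2$. Hence Theorem \ref{thm:known} makes $\Lambda\mapsto A(\Lambda)$ a functor on Mukai lattices and all their Hodge isometries. Reflections in algebraic $(-2)$-classes act trivially, as they are induced by spherical twists.

\subsection{}
Fix a very general polarized K3 surface of some degree, with rational transcendental cohomology $T$. Thus the period avoids countably many proper analytic subsets of the connected period domain $\mathcal D$ of the quadratic space $T$. Write the rational second cohomology as
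\[
V=T\oplus\QQ h,\qquad h^2=2d,\qquad d\text{ a squarefree integer},
\]
and put $n=d+1\geq2$. Unless stated otherwise, the transcendental part of each Hodge structure is identified with $T$, and isomorphisms are the identity on $T$.

For a K3 lattice $L=H^2(X,\ZZ)$ put $A(L):=A(L\oplus U)$. Automorphisms of $L$ act trivially on $A(L)$: the only non-trivial one is $-\iota^*$, for the covering involution $\iota$ of a double plane. For every isotropic line $e\subset N(\Lambda)$ there is an isomorphism
\begin{equation}\label{eq:nat}
A(\Lambda)\cong A(L_e),
\end{equation}
both sides being $A(X)$. It is natural in $(\Lambda,e)$. Indeed, in Picard number one a Hodge isometry that respects $\QQ\pt$ is composed of $-\id$, $\epsilon$, some $e^D$ and an isomorphism of surfaces.

\begin{lemma}\label{lem:inv}
Let $v\in N(\Lambda)$ with $v^2=2d$. Let $g$ be an automorphism of $\Lambda$ with $gv=\pm v$ that preserves the positive cone of $v^\perp\cap N(\Lambda)$. Then $A(g)=\id$.
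\end{lemma}

\begin{proof}
If $g$ preserves an isotropic line, use \eqref{eq:nat}. Otherwise $g$ exchanges the two isotropic lines of $v^\perp\cap N(\Lambda)\cong U_\QQ$, so it acts on this plane as the reflection in a negative vector. If $gv=-v$, the $(-1)$-eigenlattice is even, $2$-elementary and of signature $(1,1)$. It has determinant $-1$ or $-4$ and so contains an isotropic line, which was excluded. Hence $g$ is a reflection of the unimodular lattice $\Lambda$ in a negative vector, necessarily of square $-2$.
\end{proof}

\subsection{}
A \emph{grid} is an even unimodular lattice $\Gamma$ with an orthogonal decomposition
\[
\Gamma_\QQ=T\oplus\QQ v\oplus W,\qquad v\in\Gamma,\quad v^2=2d,\quad W\cong U_\QQ^{\oplus2}.
\]
Its \emph{lines} $x$ and \emph{planes} $\Pi$ are the isotropic subspaces of $W$ of dimension one and two. Each line lies in exactly two planes. Taking orthogonal complements in $\Gamma$, we obtain Mukai lattices $\Lambda_x=x^\perp/x$ and K3 lattices $L_\Pi=\Pi^\perp/\Pi$. The image of $v$ is primitive in all of them, because $d$ is squarefree.

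For $x\subset\Pi$ we have $A(\Lambda_x)\cong A(L_\Pi)$ by \eqref{eq:nat}. So a \emph{path}, i.e.\ a sequence of lines and planes each incident to the next, induces an isomorphism between the groups at its two ends.

Let $e_1,f_1$ be the standard basis of $U$. The \emph{standard grid} of a Mukai lattice $\Lambda$ is
\[
\Gamma=\Lambda\oplus U,\qquad v=f_1+de_1,\qquad W=N(\Lambda)\oplus\QQ\delta,\qquad\delta=f_1-de_1.
\]
For a line $e\subset N(\Lambda)$ one has $\Lambda_e=L_e\oplus U$, and hence $A(\Lambda_e)=A(L_e)\cong A(\Lambda)$.

\begin{proposition}\label{prop:grid}
{\rm i)} Every closed path in a grid acts by a scalar.

{\rm ii)} In the standard grid of $\Lambda$, every path between two lines $e,f\subset N(\Lambda)$ acts on $A(\Lambda)$ by a scalar.
\end{proposition}

This is proved in the next two sections. Theorem \ref{thm:main} is deduced from it in Section \ref{sec:proof}.

\section{Deformations}

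In this section $n\geq1$ and the Hodge structures are arbitrary.

\subsection{}
Let $Y$ be a projective variety of ${\rm K3}^{[n]}$-type with two-form $\sigma$. Endow $\widetilde H(Y)=\QQ\oplus H^2(Y,\QQ)\oplus\QQ$ with the Mukai extension of the Beauville--Bogomolov form. The Looijenga--Lunts--Verbitsky algebra $\so(\widetilde H(Y))$ acts on $H^*(Y,\QQ)$, see \cite{Tae}. Here $\pt\wedge\omega$ acts as the cup product with $\omega\in H^2$. The subring generated by $H^2$ is an irreducible submodule, and the lines $\CC\sigma^n$ and $\CC\sigma$ have the same stabilizer.

We say that an equivalence $\Phi\colon\Db(Y,B)\congpf\Db(Y',B')$ \emph{lies over} a Hodge isometry $g\colon\widetilde H(Y)\to\widetilde H(Y')$ if $\Phi^H$ conjugates the action of every $\xi\in\so(\widetilde H(Y))$ into that of $g\xi g^{-1}$. This determines $g$ up to sign. For $n=1$ one can take $g=\Phi^H$.

Let $\mathcal B(Y)=\Def(Y)\times(\CC,0)$. A point $(s,t)$ stands for the manifold $Y_s$ with the gerbe defined by $B+t\bar\sigma$, which need not be torsion. The period $\varpi=e^{t\bar\sigma}\sigma_s$ identifies $\mathcal B(Y)$ with the germ at $\sigma$ of the quadric in $\PP(\pt^\perp_\CC)$.

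\begin{lemma}\label{lem:deform}
Suppose that $\Phi$ lies over $g$ and that $g^{-1}\pt\notin\QQ\pt$. Then its kernel $K$ extends to a family of twisted perfect complexes over the smooth germ
\[
\mathcal H=\{(\varpi,g\varpi):\varpi\in\mathcal B(Y),\ \varpi\perp g^{-1}\pt\}\subset\mathcal B(Y)\times\mathcal B(Y').
\]
\end{lemma}

\begin{proof}
Put $b=b_2(Y)$. The product has dimension $2b-2$ and $\mathcal H$ has dimension $b-2$. Since $\Phi$ is an equivalence, $\Ext^2(K,K)\cong\Ext^2(\mathcal O_\Delta,\mathcal O_\Delta)$. By the local-to-global spectral sequence, its dimension is at most $h^2(\mathcal O)+h^1(T_Y)+h^0(\bigwedge^2T_Y)=b$.

Represent $K$ by a bounded complex of twisted vector bundles. For each parameter we look for a $\bar\partial$-superconnection $\mathbb A$ on the underlying smooth graded bundle with $\mathbb A^2=\gamma^{0,2}\cdot\id$, where $\gamma$ is the closed two-form by which the gerbe has been changed. This is a Maurer--Cartan equation in the Dolbeault complex of $\mathcal End(K)$, and it depends holomorphically on the parameter. Kuranishi's method reduces it to the vanishing of its harmonic part, which is a holomorphic map
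\[
o\colon\mathcal B(Y)\times\mathcal B(Y')\to\Ext^2(K,K),\qquad o(0)=0,
\]
cf.\ \cite{Wei}. Locally the scalar curvature term is removed by the Dolbeault lemma, and a flat superconnection is locally equivalent to a complex of holomorphic bundles \cite{Block}. So $K$ extends over every submanifold of $o^{-1}(0)$. As $\dim o^{-1}(0)\geq b-2$, it suffices to show that $o^{-1}(0)\subset\mathcal H$ as sets.

Take a solution $\mathbb A$ and any $(1,0)$-connection $\nabla$. Each term of $(\mathbb A+\nabla)^2-\gamma$, of type $(p,q)$ and of degree $k$ as an endomorphism, satisfies $p\geq q+k$. The supertrace of the exponential therefore has only components with $p\geq q$. By Chern--Weil theory, $e^{-t'\bar\sigma'}\circ\Phi^H\circ e^{t\bar\sigma}$ does not decrease $p-q$. So it maps $\sigma_s^n$ to a multiple of $\sigma'^{\,n}_{s'}$. Comparing stabilizers gives $\CC g\varpi=\CC\varpi'$.
\end{proof}

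\subsection{}
The next result deals with the opposite case.

\begin{proposition}\label{prop:points}
Let $n\geq2$ and let $\Phi$ lie over $g$, with $g\pt=\pt$. Assume that there is an equivalence $\Psi\colon\Db(Y,B)\congpf\Db(Y'',B'')$ lying over some $g''$ with $g''^{-1}\pt\in\pt^\perp\setminus\QQ\pt$. Then $\Phi$ acts on $\CH_0(Y)_\QQ$ as $\pm u_*$, for a birational map $u\colon Y\dashrightarrow Y'$ with $u_*\sigma=g\sigma$. If $(Y,B)=(Y',B')$ and $g=\id$, then $u=\id$.
\end{proposition}

\begin{proof}
Changing $B'$ by an algebraic class, we may assume that $g$ respects the grading. Put $\sigma'_s=g\sigma_s$. Write $g''^{-1}\pt=(0,\ell,*)$, where $\ell$ is a non-zero isotropic divisor class. Apply Lemma \ref{lem:deform} to $\Psi$ and to $\Phi\circ\Psi^{-1}$, and convolve. This extends $K$ to a family $\mathcal K=(K_{s,t})$ over $\Def(Y,\ell)\times(\CC,0)$.

Fix $s$. We claim that, for $t$ outside a countable set, the support of $K_{s,t}$ is isotropic for the symplectic form $\tau=\sigma'_s-\sigma_s$. Let $\widetilde Z$ be a resolution of a component of dimension $k\geq2$. It carries a twisted coherent sheaf of positive rank, so the gerbe is torsion on $\widetilde Z$. Thus $t\lambda\bar\tau$ is the $(0,2)$-part of a class $c\in H^2(\widetilde Z,\QQ)$, where $\lambda\neq0$ depends only on $s$. For a fixed K\"ahler class $\omega$ on $Y_s\times Y'_s$ we get
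\[
t\lambda\int_{\widetilde Z}\tau\bar\tau\,\omega^{k-2}=\int_{\widetilde Z}c\,\tau\,\omega^{k-2}.
\]
Each integral depends only on a rational class on $Y_s\times Y'_s$, so it takes countably many values. Outside countably many $t$ the first one must vanish, and the claim follows.

For such $t$ the support has dimension at most $2n$. So the restriction $K_{s,t,y}$ to $\{y\}\times Y'_s$ has finite support for general $y$. It is non-zero, since its convolution with the analogous deformation of the inverse kernel is a deformation of $\mathcal O_y$. By semicontinuity it has no negative self-extensions and only scalar endomorphisms. Hence it is a shift of the structure sheaf of a point. So exactly one component of the support dominates $Y_s$, and it is the graph of a meromorphic map $u_{s,t}$ with $u_{s,t}^*\sigma'_s=\sigma_s$. Any such map has degree one, because $\int(\sigma_s\bar\sigma_s)^n=\int(\sigma'_s\bar\sigma'_s)^n$.

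Now restrict $\mathcal K$ to the disc $s=0$, and let $\mathcal F^i$ be its cohomology sheaves modulo $t$-torsion. Torsion sheaves contribute zero to the class of the central fibre, so $[K]=\sum(-1)^i[\mathcal F^i_0]$ in K-theory. The $\mathcal F^i$ are flat over the disc. Hence the $\mathcal F_0^i$ have dimension at most $2n$, and their $2n$-dimensional cycles are isotropic and have total degree one over $Y$. This gives $u$, and shows that $\ch(K)$ differs from $\pm$ the graph of $u$ by cycles that do not dominate $Y$. Such cycles act trivially on $\CH_0$.

Finally, let $g=\id$. For very general $s$, the map $u_{s,t}$ acts trivially on $\ell^\perp$. Since $\ell$ is isotropic, it acts trivially on $H^2(Y_s)$. For manifolds of ${\rm K3}^{[n]}$-type this forces $u_{s,t}=\id$. The support of $\mathcal K$ is closed, so it contains the diagonal for all $(s,t)$. Therefore $u_{0,t}=\id$, and $u=\id$.
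\end{proof}

\section{Lagrangian fibrations}

Fix a grid $\Gamma$ and an orientation of the positive directions of $v^\perp\subset\Gamma$. Again $n=d+1$.

\subsection{}\label{sec:models}
Every $Y$ of ${\rm K3}^{[n]}$-type has a distinguished class of embeddings of $H^2(Y,\ZZ)$ into the unimodular lattice of signature $(4,20)$. An isometry is a parallel transport if and only if it respects this class and the orientation \cite[Sec.\ 9]{MarSurvey}. We write $\delta/2\in H^2(Y,\QQ/\ZZ)$ for the element of order two of the discriminant group.

A \emph{model} at a line $x$ consists of a projective $Y$ of ${\rm K3}^{[n]}$-type, a class $B\in H^2(Y,\QQ)$, and an orientation preserving Hodge isometry
\[
\eta\colon e^{-B}\bigl(\ZZ\oplus H^2(Y,\ZZ)\oplus\ZZ\bigr)\congpf v^\perp,\qquad\eta(\pt)=\pm x,
\]
such that the induced embedding $H^2(Y,\ZZ)\subset\Lambda_x$ is distinguished. We identify $\eta$ with $-\eta$. Note that $\NS(Y)_\QQ\cong(x^\perp\cap W)/x$ has dimension two. The category of the model is $\Db(Y,B+\delta/2)$; this shift is the one found in \cite{Bec,MarIso}. An \emph{equivalence of models} is an equivalence of their categories lying over $\eta'^{-1}\eta$.

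By the Torelli theorem, the ample cones of the models at $x$ are the chambers of a decomposition of the positive cone, and two models with the same chamber differ only by an algebraic change of $B$. The walls are orthogonal to integral classes of negative square bounded in terms of $n$. See \cite{MarSurvey} and \cite[Sec.\ 1]{MSYZ}. We need two kinds of models.

i) Let $x\subset\Pi$ and let $X_\Pi$ be the K3 surface with lattice $L_\Pi$. Its Picard group is generated by an ample class $h$ of square $2d$. Write $\Lambda_x=\Lambda(X_\Pi,B_0)$, so that $v=\pm(0,h,*)$. The moduli space of stable twisted sheaves with this Mukai vector \cite{Yos} gives the \emph{Lagrangian model} $Y(x,\Pi)$. It is fibred over $|h|\cong\PP^n$. The fibre over a smooth curve $C$ is a torsor under its Jacobian $J_C$.

ii) Suppose that $\Gamma=\Lambda\oplus U$ with $\Lambda$ a Mukai lattice and $v\in U$. For a line $e\subset N(\Lambda)$ write $\Lambda=\Lambda(S,B)$ with $e=\pt$ and the correct orientation. Then $(S^{[n]},B)$ is a model at $e$, the \emph{Hilbert model}.

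By the McKay correspondence, the category in ii) is that of $\mathfrak S_n$-equivariant twisted sheaves on $S^n$. An equivalence $\Phi$ of surfaces with kernel $K$ induces an equivalence $\Phi^{[n]}$ with equivariant kernel $K^{\boxtimes n}$ \cite{Plo}. With our shift by $\delta/2$, it lies over $\Phi^H\oplus\id_{\QQ\delta}$ \cite[Sec.\ 7]{Bec}, \cite[Sec.\ 7]{MarIso}. The references treat untwisted surfaces. The construction is unchanged in the twisted case, since the cocycles on $S^n$ and $S^{[n]}$ are pulled back from $S^{(n)}$. The cohomological formula follows by deforming $\Phi$, using Lemma \ref{lem:deform}, to one of the dense set of points where both Brauer classes are trivial.

\subsection{}
We now show that there are enough equivalences.

\begin{lemma}\label{lem:poincare}
Let $x,x'$ be a basis of $\Pi\cap\Gamma$. There is an equivalence of models from $Y(x',\Pi)$ to $Y(x,\Pi)$ whose kernel, over the generic point of $|h|$, is a line bundle on the fibre product that induces $\pm\id\colon J_C\to\widehat J_C=J_C$.
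\end{lemma}

\begin{proof}
The primitive vector $v\in L_\Pi$ lies in a hyperbolic plane. Lift this to a hyperbolic plane $U\subset\Pi^\perp\cap\Gamma$ containing $v$, and write $\Gamma=\Lambda\oplus U$. The generator $\delta$ of $v^\perp\cap U$ lies in $T\oplus\Pi$, so its component $\delta_T$ in $T$ has square $-2d$.

Replace the period for the moment by a very general point of the divisor $\delta_T^\perp\subset\mathcal D$. Then $\Lambda$ is a Mukai lattice, and $N(\Lambda)$ has signature $(2,2)$ and contains $\Pi$. Write $\Lambda=\Lambda(S,B)$ with $x=\pt$, choosing the ample chamber adjacent to $\Pi/x$. Then $S$ is elliptic of Picard number two, with fibre class $F$, and $x'=\pm(0,F,*)$. The moduli space $S'$ with this Mukai vector is an elliptic K3 surface, and the universal twisted sheaf defines an equivalence $\Phi$ \cite{Yos}. So $\Phi^{[n]}$ is an equivalence between the Hilbert models at $x'$ and $x$. Both are fibred over $\PP^n$. Over a general point of $\PP^n$, the kernel is a line bundle on the product of the two fibres which puts them in duality.

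Change the $B$-fields by algebraic classes so that $\eta(1,0,0)$ and $\eta'(1,0,0)$ lie in $W$. By Lemma \ref{lem:deform}, the kernel deforms over an open subset of $\mathcal D$, with constant cocycles. The manifolds stay projective, since they carry a divisor class of positive square. The fibrations deform by \cite{Mat}, and being an equivalence is an open condition.

The description of the kernel persists as well. For $y$ near a general fibre, $K_y$ is still a simple sheaf, supported in the preimage of a small ball in $\PP^n$. Functions on the ball act on it by scalars, so it lives on one fibre. It is locally generated by one element and has generic rank one there, so it is a line bundle. This fibre depends only on the fibre through $y$, which is compact and connected. Being a duality is a topological condition.

The objects obtained are algebraic. Spread out over $\overline\QQ$, they form countably many algebraic families whose periods cover an open subset of $\mathcal D$. So one of these families dominates an arithmetic quotient of $\mathcal D$. By parallel transport in that family, such an equivalence exists for every very general period, in particular for the original one. There the two models are $Y(x',\Pi)$ and $Y(x,\Pi)$, since their chambers are adjacent to $\Pi$.

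We have obtained a birational self-map $\rho$ of $|h|$ and an isomorphism $J_C\cong J_{\rho(C)}$ over the generic point. As the models have Picard number two, their generic fibres have one-dimensional $\Pic_\QQ$. So this isomorphism respects the principal polarizations, and by the Torelli theorem for curves it comes, up to sign, from a birational automorphism of the universal curve. The universal curve is a projective bundle over $X_\Pi$, so this automorphism comes from one of $X_\Pi$. That is the identity or the involution of a double plane. In both cases $\rho=\id$ and the map on $J_C$ is $\pm\id$.
\end{proof}

\begin{lemma}\label{lem:markman}
Let $x,x'$ be lines such that $r=|(x.x')|\geq2$ and $\ZZ x+\ZZ x'+\ZZ v$ is primitive in $\Gamma$. Two models at $x$ and $x'$ are equivalent if some class in $\{x,x'\}^\perp\cap W$ is, up to signs, ample on both.
\end{lemma}

\begin{proof}
This is a restatement of results of Markman \cite{MarIso} and Kapustka and Kapustka \cite{KK}, in the form of \cite[Lem.\ 1.1, Lem.\ 1.2, Thm.\ 1.3]{MSYZ}. Let $S$ have Picard group $\ZZ H$ with $H^2=2r(r+1)$, and let $S'$ be the moduli space of bundles with Mukai vector $(r,H,r+1)$. The universal bundle induces an equivalence of the Hilbert schemes, whose kernel is a vector bundle $E$, and a rational Hodge isometry $\psi$ of their second cohomology groups. Consider two projective varieties with parallel transports to these Hilbert schemes, for which $\psi$ is a Hodge isometry taking some K\"ahler class to a K\"ahler class. The results say that $E$, twisted so that $c_1=0$, deforms to the kernel of an equivalence between them.

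The two Hilbert schemes are models for $\widetilde H(S,\ZZ)\oplus U$, at the lines $\pt$ and $(r,H,r+1)$. Together with $v$, these span a primitive sublattice $U(r)\oplus\langle2d\rangle$. By Nikulin's uniqueness theorem for primitive embeddings, some isometry onto $\Gamma$ takes the three vectors to $x,\pm x',v$. It can be chosen to preserve the orientation, as the orthogonal complement contains $U$. It induces the required parallel transports. The property of lying over $\eta'^{-1}\eta$ is invariant under deformation.
\end{proof}

\begin{corollary}\label{cor:conn}
Any two models are equivalent.
\end{corollary}

\begin{proof}
Any two primitive vectors of a plane are joined by a chain of bases. By Lemma \ref{lem:poincare} it is therefore enough to consider two models at the same line $x$. Let $H_1,H_2$ be ample classes on them, in the same component of the positive cone of $(x^\perp\cap W)/x$.

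Choose a plane $\Pi\not\supset x$ and a basis $a,b$ of $\Pi\cap\Gamma$ with $a\perp x$. The lattices $\ZZ a+\ZZ b+\ZZ v$ and $\ZZ x+\ZZ v$ are primitive, and $x,a,b,v$ are independent modulo almost all primes. So for $x'=ia+jb$ with $i,j$ coprime, the primitivity of $\ZZ x+\ZZ x'+\ZZ v$ excludes only one point of $\PP^1(\mathbb F_p)$ for each of finitely many $p$. We can satisfy it with $|j|$ arbitrarily large.

Identify the N\'eron--Severi spaces at $x$ and $x'$ through $\{x,x'\}^\perp$. Suppose that a wall $w^\perp$ for $x'$ meets the segment $[H_1,H_2]$. Since $w^2$ is bounded, $(w.a)$ is bounded independently of $x'$. But $a$ is divisible by $j$ modulo $x'$, so $j$ divides $(w.a)$. For large $|j|$ we get $(w.a)=0$. Then $w$ is isotropic, which is absurd. So $H_1$ and $H_2$ lie in one chamber for $x'$, and we apply Lemma \ref{lem:markman} twice.
\end{proof}

\subsection{}\label{sec:Omega}
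For a moduli space $M$ of stable objects on a twisted K3 surface with Mukai lattice $\Lambda$, let
\[
Z\colon\CH_0(M)_{\rm hom}\to A(\Lambda),\qquad[F]-[F']\mapsto\ch_2(F)-\ch_2(F').
\]
The following consequence of \cite{BM} holds in any Picard number, cf.\ \cite{LYZ}.

\begin{lemma}\label{lem:bir}
Let $u\colon M\dashrightarrow M'$ be a birational map of moduli spaces, for primitive Mukai vectors $v\in\Lambda$, $v'\in\Lambda'$ of positive square and generic stability conditions. On a dense open set, $u$ is induced by an equivalence, possibly composed with dualization. In particular, $u_*\colon v^\perp\to v'^\perp$ extends to a Hodge isometry $g\colon\Lambda\to\Lambda'$ with $Z\circ u_*=\pm A(g)\circ Z$.
\end{lemma}

\begin{proof}
The isometry $u_*$ extends by \cite[Sec.\ 9]{MarSurvey}. Up to sign and dualization, it lifts to an equivalence that identifies $M$ with a moduli space for $v'$ and some stability condition in the distinguished component. By \cite[Thm.\ 1.1 and Sec.\ 10]{BM}, this space is mapped birationally to $M'$ by an autoequivalence or anti-autoequivalence, which acts on $v'^\perp$ through the group generated by the exceptional reflections. The composition $u'$ is birational, and $u'_*$ differs from $u_*$ by an element of this group. Both respect the movable cones, so $u'_*=u_*$ and $u'=u$.
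\end{proof}

For a model $Y$, let $\Omega\subset\CH(Y)_\QQ$ be spanned by the images of the groups $\CH_0(Y')_\QQ$ under all equivalences from models $Y'$ to $Y$. By Corollary \ref{cor:conn}, the auxiliary equivalence $\Psi$ in Proposition \ref{prop:points} always exists. So a self-equivalence of the model $Y$ acts by a sign on each of these images. The signs agree, because the images of the point class lie in the irreducible submodule generated by $H^2$. Thus \emph{the space $\Omega$ is independent of the model, canonically up to sign}.

By Proposition \ref{prop:points} again, all models at $x$ define the same subspace $\CH_0(x)\subset\Omega$. Two of them are compared by a birational map whose action on $v^\perp\subset\Lambda_x$ fixes $T$ and the positive cone. Lemmas \ref{lem:bir} and \ref{lem:inv} therefore show that the Lagrangian and Hilbert models at $x$ all define the same map
\[
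Z\colon\CH_0(x)_{\rm hom}\to A(\Lambda_x),
\]
up to sign.

\subsection{}\label{sec:sl2}
Write $W=V_1\otimes V_2$ with $\dim V_i=2$, so that $\so(W)=\slie(V_1)\times\slie(V_2)$. The lines are the $s\otimes t$, and the planes are the $s\otimes V_2$ and the $V_1\otimes t$. Let $\nu_\Pi\in\so(W)$ be a generator of $\bigwedge^2(\Pi\cap\Gamma)$. For $\Pi=V_1\otimes t$ it is a nilpotent element of $\slie(V_2)$ with kernel $t$, and symmetrically for $s\otimes V_2$.

On the cohomology of a model at $x\subset\Pi$, the element $\nu_\Pi$ acts as the product with a divisor class generating $\Pi/x$. Tensoring with this line bundle preserves $\Omega$, because the isometry $\exp(\nu_\Pi)$ of $\Gamma$ permutes the models. The resulting unipotent operator on $\Omega$ depends neither on the model nor on $x\subset\Pi$, since two choices differ by a self-equivalence. Let $\mathsf n_\Pi$ be its logarithm, i.e.\ the product with the divisor. Two planes of different rulings share a line, so their operators commute.

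We claim that $\nu_\Pi\mapsto\mathsf n_\Pi$ defines an action of $\so(W)$ on $\Omega$. To see this, recall the following from \cite{Bea}. Let $J$ be an abelian variety of dimension $n$ with a symmetric principal polarization $\theta$. Then $\SL_2$ acts algebraically on $\CH(J)_\QQ$, the upper unipotent matrices by $e^{a\theta}$ and the Weyl element by the Fourier transform. Moreover,
\[
\CH_0(J)_\QQ=\bigoplus_{k=0}^n\CH_0(J)_{(k)},
\]
where the $k$-th summand consists of highest weight vectors of weight $n-k$. The summand for $k=0$ is spanned by $\theta^n$. The sum map identifies the summand for $k=1$ with $J_\QQ$ and kills the others. Let $M(J)$ be the $\slie_2$-module generated by $\CH_0(J)_\QQ$.

Fix $\Pi=s\otimes V_2$, and let $C\in|h|$ be very general. For each $x\subset\Pi$, a multisection gives an isogeny from the generic fibre of $Y(x,\Pi)$ to the Jacobian. Take a point over $0$ as the origin of the fibre over $C$. This defines a push-forward
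\[
i_{C,x}\colon\CH(J_C)_\QQ\to\CH(Y(x,\Pi))_\QQ,
\]
and $\theta$ spans the rational Picard group of the generic fibre. Hence the line bundle in Lemma \ref{lem:poincare} has first Chern class $a\theta_1+b\theta_2\pm P$, where $P$ is the Poincar\'e class and $a,b\in\QQ$. Up to sign it acts as an element of $\SL_2(\QQ)$.

Fix one line $x_0\subset\Pi$ and put $i_C=i_{C,x_0}$. Composing the equivalences of Lemma \ref{lem:poincare}, we find
\begin{equation}\label{eq:gamma}
i_{C,x}=\pm\,i_C\circ\gamma_x,\qquad\gamma_x\in\SL_2(\QQ)\text{ independent of }C.
\end{equation}
The image of $M(J_C)$ lies in $\Omega$. Indeed, $\Omega$ is stable under products with divisors, and $M(J_C)$ is generated under $\theta$ by the Fourier transforms of zero-cycles.

Let $\Pi'$ be the second plane through $x$. Its divisor restricts to a non-zero multiple of $\theta$ on the fibres of $Y(x,\Pi)$. By \eqref{eq:gamma},
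\[
\mathsf n_{\Pi'}\circ i_C=i_C\circ\xi_x\quad\text{on }M(J_C),
\]
where $\xi_x\in\slie_2$ is a non-zero multiple of $\gamma_x\theta\gamma_x^{-1}$. The same formula holds for $\nu_{\Pi'}$ in cohomology. There $i_C$ is injective on $\QQ[\theta]$, which is a faithful $\slie_2$-module. So $\nu_{\Pi'}\mapsto\xi_x$ extends to an isomorphism of Lie algebras $\slie(V_2)\cong\slie_2$.

Every zero-cycle can be moved to very general fibres, so the spaces $i_CM(J_C)$, for all $s$ and $C$, span $\Omega$. Thus $\slie(V_2)$ acts on $\Omega$, and the action is locally finite. The same holds for $\slie(V_1)$, and the two actions commute. This proves the claim.

\subsection{}
We can now prove Proposition \ref{prop:grid}. Let $\pr_i$ be the projection of $\Omega$ onto its $S^{n-1}V_i$-isotypic part, and write
\[
\pr_1\pr_2\Omega=\Omega_1\otimes S^{n-1}V_1\otimes S^{n-1}V_2.
\]
On the zero-cycles of a fibre of $Y(x,s\otimes V_2)$, the projection $\pr_2$ picks out the summand $k=1$. The class $i_{C,x}(\theta^n)$ is a product of divisors, so it does not depend on $C$. In degree zero, $Z\circ i_{C,x}$ is the sum map followed by the natural map $J_C\to A(X_\Pi)$. Hence $\pr_2$ maps $\CH_0(x)$ to $\CH_0(x)_{\rm hom}$, and $Z\circ\pr_2=Z$ on $\CH_0(x)_{\rm hom}$. By \ref{sec:Omega} the same is true for $\pr_1$.

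Divisors annihilate zero-cycles. For $x=s\otimes t$ we therefore have
\[
\pr_1\pr_2\CH_0(x)=I_x\otimes x^{n-1},\qquad x^{n-1}:=s^{n-1}\otimes t^{n-1},
\]
for a subspace $I_x\subset\Omega_1$. We obtain a surjection
\[
Z_x\colon I_x\to A(\Lambda_x),\qquad a\mapsto Z(a\otimes x^{n-1}).
\]

i) Let $\Pi=s\otimes V_2$ and $\mathbf J=\bigoplus_C(J_C)_\QQ$. On the submodules generated by the summands $k=1$, the maps $\pr_1\circ i_C$ define an $\slie(V_2)$-linear map
\[
\mathbf J\otimes S^{n-1}V_2\to\Omega_1\otimes s^{n-1}\otimes S^{n-1}V_2.
\]
By Schur's lemma it is induced by a map $\mu\colon\mathbf J\to\Omega_1$. By \eqref{eq:gamma}, for every $x\subset\Pi$ we have $I_x={\rm im}(\mu)$, and $Z_x\circ\mu$ is a non-zero multiple of the natural map $\mathbf J\to A(L_\Pi)\cong A(\Lambda_x)$. The same applies to the other ruling. So $I=I_x$ is independent of $x$, and every path from $x$ to $x'$ transforms $Z_x$ into a multiple of $Z_{x'}$. As $Z_x$ is surjective, this proves i).

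ii) Choose distinct isotropic lines $x_1=e,\ x_2=f,\ x_3,\dots,x_{2n}$ in $N(\Lambda)$. The $x_i^{n-1}\in S^{n-1}N(\Lambda)$ are $2n$ points on a rational normal curve of degree $2n-2$. So they satisfy a unique linear relation $\sum\lambda_ix_i^{n-1}=0$, and all $\lambda_i$ are non-zero. For $a\in I$ we get $\sum\lambda_i\,a\otimes x_i^{n-1}=0$ in $\Omega$.

Write $\Lambda=\Lambda(S,B)$ and compare the Hilbert models at the $x_i$ with $S^{[n]}$ by equivalences of the form $\Phi^{[n]}$. View $\Omega$ in the rational equivariant twisted K-group of $S^n$, and forget the group action. Then contract the last $n-1$ factors with an object $G\in\Db(S,B)$, by applying $R\Hom(G^{\boxtimes(n-1)},-)$ relative to the first factor.

A general point of the Hilbert model at $x_i$ corresponds to the sum of all permutations of $E_1\boxtimes\dots\boxtimes E_n$, where the $E_j$ have Mukai vector $x_i$. It is sent to $(n-1)!\,\chi(G,x_i)^{n-1}\sum_j[E_j]$. With suitable signs for the $Z_{x_i}$, our relation thus becomes
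\[
\sum_i\lambda_i\,\chi(G,x_i)^{n-1}Z_{x_i}(a)=0\quad\text{in }A(\Lambda).
\]
This holds for all $G$, so $\sum\lambda_iZ_{x_i}(a)\otimes x_i^{n-1}=0$. By the uniqueness of the relation, $Z_{x_i}(a)\in A(\Lambda)$ does not depend on $i$. Since a path from $e$ to $f$ transforms $Z_e$ into a multiple of $Z_f$, this proves ii).\qed

\section{Proof}\label{sec:proof}

\subsection{}
Suppose first that $X$ is very general. An \emph{edge} is a Mukai lattice $\Lambda$ with two distinct isotropic lines $e,f\subset N(\Lambda)$. It joins $L_e$ to $L_f$ and acts by $A(L_e)\cong A(\Lambda)\cong A(L_f)$.

Identify all $T(X_i)$ with $T$ by means of the $\Phi_i^T$. This is consistent, since their composition fixes $H^{2,0}$ and hence $T$. Each $\Phi_i$ then gives an edge, or an isomorphism of K3 lattices if it preserves $\QQ\pt$. It suffices to show that \emph{every closed path of edges acts by a scalar}. Indeed, by Mumford's theorem a correspondence that acts on $A(X)$ by a scalar acts on $H^{2,0}(X)$ by the same scalar. In this subsection and the next we work up to scalars.

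Identify $\{e,f\}^\perp\subset\Lambda_\QQ$ with $V=T\oplus\QQ h$. This is unique up to the reflection $s_h$, and realizes $L_e$ and $L_f$ as lattices in $V$. Call the edge \emph{polarized} if $h\in\Lambda$. Every line of a grid, with its two planes, defines a polarized edge.

We first reduce to polarized edges. For a K3 lattice $L$, let $L^\flat$ be the K3 lattice attached to the isotropic line $\QQ(h+\delta)$ of $L\oplus U$, so that $A(L)\cong A(L^\flat)$. The sign of $h$ is irrelevant, as one sees by applying $-\id_U$. Given any edge $(\Lambda,e,f)$, consider the line $\ell=\QQ(h+\delta)$ in the standard grid, and the path
\[
e\subset\langle e,\ell\rangle\supset\ell\subset\langle f,\ell\rangle\supset f.
\]
Its planes have lattices $L_e^\flat$ and $L_f^\flat$. By Proposition \ref{prop:grid}, ii), the given edge acts as the polarized edge $(\Lambda_\ell,e,f)$ from $L_e^\flat$ to $L_f^\flat$.

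So consider a closed path of polarized edges. It lifts to a path of lattices in $V$ containing $h$, from some $L$ to $L$ or to $s_hL$. In the second case we close it up as follows. The autoequivalence
\begin{equation}\label{eq:refl}
T_{\mathcal O}\circ(\mathcal O(h)\otimes-)\circ T_{\mathcal O}
\end{equation}
acts trivially on $A$ and on $T$. It maps $\pt$ to $(d,-h,1)$ and $(0,h,2)$ to $(0,-h,2)$. So the lines $\pt$ and $(d,-h,1)$ of $L\oplus U$ define a polarized edge from $L$ to $s_hL$ which acts as $A(s_h)$. It remains to treat closed paths of lattices in $V$.

\subsection{}
For a polarized edge put $N_0=\Lambda\cap\langle e,f\rangle_\QQ$. In a basis starting with $e$, its intersection matrix is $\left(\begin{smallmatrix}0&m\\m&2c\end{smallmatrix}\right)$ with $m>0$, and we may assume that $(e.f)=m^2/\gcd(m,c)$. We call $m$ the \emph{order} of the edge.

If $m=1$, then $L_e=L_f$ and the edge acts trivially, since a $(-2)$-reflection exchanges $e$ and $f$. If $N_0\cong U(p)$ for a prime $p$, we call the edge \emph{prime}. Then $L_e$ and $L_f$ are $p$-neighbours: $M=L_e\cap L_f=\Lambda\cap V$ has index $p$ in both. Conversely, any two neighbours containing $h$ are joined by a prime edge, obtained by gluing $M$ with $U(p)$.

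\begin{lemma}\label{lem:prime}
Every polarized edge acts as a path of prime edges with the same ends. All prime edges between two given neighbours act in the same way.
\end{lemma}

\begin{proof}
Make $\Lambda\oplus U$ into a grid, this time with $v=h$ and $W=(N_0\oplus U)_\QQ$. If $x\in N_0\oplus U$ is primitive and isotropic, its edge has order $m/{\rm div}(x)$, where ${\rm div}(x)>0$ generates $(x.N_0\oplus U)$. For an integer $j\neq0$, the four lines spanned by
\[
e_1,\qquad e,\qquad jf_1+e,\qquad jf-(e.f)e_1
\]
form a closed path, to which Proposition \ref{prop:grid}, i) applies. The first line gives the original edge, and the second an edge of order one.

Let $j=p$ be a prime divisor of $m$. The third line has divisibility $p$, and the fourth has divisibility $\gcd(m,(e.f)/p)$. The latter exceeds one unless $m=p$ and $p\mid c$, i.e.\ unless the edge is prime. The first assertion follows by induction on $m$.

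A prime edge with given ends is determined by the generator $z$ of $L_e/M$ for which $z+e/p\in\Lambda$. Take $j$ prime to $p$. Now the fourth line gives an edge of order one. The third gives a prime edge with the same ends as the first, and hence the same action. Modulo $jf_1+e$ we have $e=-jf_1$, so $z$ is replaced by $-z/j$. Every generator is obtained in this way.
\end{proof}

Fix an even unimodular lattice $L_0\subset V$ containing $h$. For another such lattice $L$ put $M=L\cap L_0$. Then $M^*/M=L/M\oplus L_0/M$ is a sum of two isotropic subgroups in duality. For a subgroup $G\subset L_0/M$ with annihilator $G^\perp\subset L/M$, let $L[G]$ be the lattice corresponding to $G^\perp\oplus G$. It is even, unimodular and contains $h$. A composition series of $L_0/M$ thus gives a path of prime edges from $L$ to $L_0$.

The action $\tau_L\colon A(L)\to A(L_0)$ of this path does not depend on the composition series. As in the proof of the Jordan--H\"older theorem, it is enough to compare $G\subset G_1\subset G_3$ with $G\subset G_2\subset G_3$, where $G_3/G=G_1/G\oplus G_2/G$ and the summands have prime orders $p$ and $q$, possibly equal. The lattice $L[G]\cap L[G_3]$ has the discriminant form of $U(p)\oplus U(q)$. Gluing the two gives a grid with $v=h$. Its four coordinate planes have the lattices $L[G]$, $L[G_1]$, $L[G_3]$, $L[G_2]$, and its four coordinate lines give prime edges. So Proposition \ref{prop:grid}, i) applies again.

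Finally, let $L,L'$ be $p$-neighbours and $M'=L\cap L'$. The lattice $(L_0\cap M'^*)+M'$ is even and self-dual, so it is $L$ or $L'$, say $L'$. Then there is $z\in L_0$ with $L'=M'+\ZZ z$. Hence $L'=L[G]$, where $G$ is the group of order $p$ generated by $z$. A composition series starting with $G$ shows that the prime edge from $L$ to $L'$ acts as $\tau_{L'}^{-1}\circ\tau_L$.

Therefore closed paths of prime edges act by scalars. By Lemma \ref{lem:prime}, this proves Theorem \ref{thm:main} for very general $X$ of any degree.

\subsection{}
Now let $X$ be arbitrary. We modify the chain, without changing its action on $A(X)$ and $T(X)$, so that it deforms.

An equivalence with a kernel of rank zero is a composition of two with kernels of non-zero rank. For this, pass through the surface attached to an isotropic line that is orthogonal to neither of the two point classes. So assume that all ranks are non-zero, and choose the $B$-fields such that all kernels have $c_1=0$. Then $\Phi_i^H$ restricts to a Hodge isometry $\psi_i\colon H^2(X_{i-1},\QQ)\to H^2(X_i,\QQ)$.

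The composition $\psi_k\circ\dots\circ\psi_1$ is trivial on $T(X)$. So it is a product of reflections $s_b$ with $b\in\NS(X)$ and $b^2\neq0$. The autoequivalence \eqref{eq:refl}, with $b$ in place of $h$, has $\psi=s_b$ and acts trivially on $A(X)$. Appending such functors, we achieve $\psi_k\circ\dots\circ\psi_1=\id$.

Choose an ample class $h_0$ on $X$ such that no $h_i=\psi_i\circ\dots\circ\psi_1(h_0)$ is orthogonal to a $(-2)$-class in $\NS(X_i)$. Shifts and spherical twists in twisted line bundles on $(-2)$-curves realize $-\id$ and the Weyl group of $X_i$, for any Brauer class. Compose $\Phi_i$ with such functors, and $\Phi_{i+1}$ with functors realizing the inverse isometry. In this way all $h_i$ become ample.

The $\psi_i$ identify the polarized deformation spaces of the $(X_i,h_i)$, and the family of $X_k$ is that of $X_0$. By Lemma \ref{lem:deform} for $n=1$, the whole chain deforms. On a very general fibre it fixes the two-form, so it acts as $\id$ on $A$. In a projective family, a relative cycle is rationally trivial on a countable union of closed subsets of the base. Hence the chain acts as $\id$ on $A(X)$ as well. This concludes the proof of Theorem \ref{thm:main}, and of Corollary \ref{cor:functor}.\qed

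\subsection{}
It remains to prove Corollary \ref{cor:HK}. If $M$ is of ${\rm K3}^{[n]}$-type and has Picard number at least four, the algebraic part of its distinguished unimodular overlattice has rank at least five. It is isotropic by Meyer's theorem, so $M$ is birational to a twisted moduli space by the Torelli theorem. Since $\CH_0$ is a birational invariant, we may assume that $M$ is a moduli space.

Let $u$ be symplectic, and let $\Phi$ be the equivalence provided by Lemma \ref{lem:bir}. Dualization does not affect $\ch_2$, so $Z\circ u_*=\Phi^A\circ Z$. By Mumford's theorem $\Phi^T$ fixes the two-form, and by Theorem \ref{thm:main} we get $\Phi^A=\id$. Hence there is a class $z_0$ with $Z(u_*\zeta-\zeta)=\deg(\zeta)z_0$ for all zero-cycles $\zeta$. The top Chern class of $M$ has non-zero degree and is fixed by $u_*$ \cite{Rie}, so $z_0=0$.

Thus the objects corresponding to a general point $y$ and to $u(y)$ have the same $\ch_2$ in the Chow group. By the theorem of Marian and Zhao \cite{MZ}, which also holds for twisted surfaces \cite{CLZZ}, this means that $y$ and $u(y)$ are rationally equivalent.\qed

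\begin{thebibliography}{99}

\bibitem{Bai} D.\ Z.\ Bai, \emph{Arinkin's sheaf and Hilbert schemes}, arXiv:2611.26699.

\bibitem{BM} A.\ Bayer, E.\ Macr\`\i, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent.\ Math.\ 198 (2014).

\bibitem{Bea} A.\ Beauville, \emph{The action of $\SL_2$ on abelian varieties}, J.\ Ramanujan Math.\ Soc.\ 25 (2010).

\bibitem{Bec} T.\ Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos.\ Math.\ 159 (2023).

\bibitem{Block} J.\ Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc.\ Lecture Notes 50 (2010).

\bibitem{CL} Z.\ Chen, Z.\ Li, \emph{Bloch's conjecture for (anti-)symplectic automorphisms of K3 surfaces}, arXiv:2610.39368.

\bibitem{CLZZ} Z.\ Chen, Z.\ Li, R.\ Zhang, X.\ Zhang, \emph{Filtrations on the derived category of twisted K3 surfaces}, arXiv:2402.13793.

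\bibitem{HaSh} M.\ Hartlieb, S.\ Shah, \emph{Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components}, arXiv:2603.11350.

\bibitem{HuySph} D.\ Huybrechts, \emph{Chow groups of K3 surfaces and spherical objects}, J.\ Eur.\ Math.\ Soc.\ 12 (2010).

\bibitem{HuyMSRI} D.\ Huybrechts, \emph{Chow groups and derived categories of K3 surfaces}, arXiv:0912.5299.

\bibitem{HuyFin} D.\ Huybrechts, \emph{Symplectic automorphisms of K3 surfaces of arbitrary order}, arXiv:1205.3433.

\bibitem{HuyIso} D.\ Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment.\ Math.\ Helv.\ 94 (2019).

\bibitem{HMS} D.\ Huybrechts, E.\ Macr\`\i, P.\ Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math.\ J.\ 149 (2009).

\bibitem{HS} D.\ Huybrechts, P.\ Stellari, \emph{Proof of C\u ald\u araru's conjecture}, Adv.\ Stud.\ Pure Math.\ 45 (2006).

\bibitem{KK} G.\ Kapustka, M.\ Kapustka, \emph{Constructions of derived equivalent hyper-K\"ahler fourfolds}, arXiv:2312.14543.

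\bibitem{LYZ} Z.\ Li, X.\ Yu, R.\ Zhang, \emph{Bloch's conjecture for (anti-)autoequivalences on K3 surfaces}, arXiv:2305.10078.

\bibitem{MZ} A.\ Marian, X.\ Zhao, \emph{On the group of zero-cycles of holomorphic symplectic varieties}, \'Epijournal G\'eom.\ Alg\'ebrique 4 (2020).

\bibitem{MarSurvey} E.\ Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc.\ Math.\ 8 (2011).

\bibitem{MarIso} E.\ Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos.\ Math.\ 160 (2024).

\bibitem{Mat} D.\ Matsushita, \emph{On deformations of Lagrangian fibrations}, Progr.\ Math.\ 315 (2016).

\bibitem{MSYZ} D.\ Maulik, J.\ Shen, Q.\ Yin, R.\ Zhang, \emph{The $D$-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2408.14775.

\bibitem{Plo} D.\ Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv.\ Math.\ 216 (2007).

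\bibitem{Rei} E.\ Reinecke, \emph{Autoequivalences of twisted K3 surfaces}, Compos.\ Math.\ 155 (2019).

\bibitem{Rie} U.\ Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math.\ 145 (2014).

\bibitem{Tae} L.\ Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom.\ Topol.\ 27 (2023).

\bibitem{Voi} C.\ Voisin, \emph{Symplectic involutions of K3 surfaces act trivially on $\CH_0$}, Doc.\ Math.\ 17 (2012).

\bibitem{Wei} Z.\ Wei, \emph{Deformations of cohesive modules on compact complex manifolds}, arXiv:2308.01266.

\bibitem{Yos} K.\ Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv.\ Stud.\ Pure Math.\ 45 (2006).

\end{thebibliography}

\end{document}
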